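\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Predator--prey systems with dispersal]{Predator--prey systems with dispersal: global dynamics, a sharp threshold and stable oscillations}
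\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Lotka--Volterra predator--prey system
$$
u_t=d_1\Delta u+u(m_1-u-bv),\qquad v_t=d_2\Delta v+v(m_2+cu-v)
$$
in a bounded domain of $\R^N$, and ask whether its positive solutions must settle to a steady state. We first prove that they do if $bc\le 9+6\sqrt3$, for every domain, all diffusion rates and all growth rates $m_1(x),m_2(x)$, under Dirichlet or Neumann conditions. In this range a coexistence state attracts all positive solutions, and the same holds for nonlocal dispersal. We then show that the constant is optimal. Whenever $bc>9+6\sqrt3$ and $N\ge2$, there is a Dirichlet problem with constant coefficients that has a stable, nonconstant, positive time-periodic solution. Lastly, on an interval with variable growth rates, we show that the unique coexistence state can be unstable and accompanied by a stable cycle.
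\end{abstract}

\subjclass[2020]{Primary 35K57, 35B40; secondary 35B10, 92D25}
\keywords{Predator--prey system, principal eigenvalue, nonlocal dispersal, global dynamics, periodic solution}

\maketitle
\tableofcontents

\section{Introduction and main results}

We study the long-time behavior of the predator--prey system
\begin{equation}\label{main}
\begin{cases}
u_t=d_1\D u+u\,(m_1(x)-u-bv),\\
v_t=d_2\D v+v\,(m_2(x)+cu-v),
\end{cases}
\qquad t>0,\quad x\in\Om,
\end{equation}
where $\Om\subset\R^N$ is a smooth bounded domain. Our standing assumptions are as follows.

\begin{itemize}
\item[\bf(H1)] $\D$ is either the Laplacian with the Dirichlet or Neumann condition (the \emph{local case}), or
$$
\D u(x)=\int_\Om J(x-y)u(y)\,dy-u(x),\quad x\in\ol\Om,
$$
where $J\in C(\R^N)$ is an even probability density with $J(0)>0$ (the \emph{nonlocal case}).
\item[\bf(H2)] $d_1,d_2,b,c$ are positive constants, and $m_1,m_2$ are H\"older continuous on $\ol\Om$.
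\end{itemize}

Here $u$ and $v$ are the densities of the prey and the predator. The densities are scaled so that both self-limitation coefficients equal one; thus $bc$ compares predation with self-limitation. A \emph{positive solution} is one whose two initial values are continuous, nonnegative and not identically zero, and vanish on $\partial\Om$ in the Dirichlet case. By scalar comparison it is global, bounded, and positive for $t>0$. A \emph{coexistence state} is a steady state in $C(\ol\Om)^2$ with both components positive in $\Om$.

Without dispersal, a positive equilibrium attracts all positive solutions, whatever $b$ and $c$ are. This remains true for constant $m_1,m_2$ and the Neumann condition \cite{dMR}. Much less is known when a hostile boundary or a variable growth rate makes the steady state nonconstant. Existence of coexistence states was characterized in the work of Blat and Brown \cite{BB} and Dancer \cite{Da}; see \cite{LM21} for variable coefficients. Uniqueness on an interval is due to L\'opez-G\'omez and Pardo \cite{LP}, and radial solutions were treated in \cite{DLO}. These arguments do not give stability. Yamada \cite{Ya} proved stability in restricted ranges of the parameters, and Huang, Li and Shi \cite{HLS} proved local stability when the two species have the same diffusion and growth rates. Ni, Shi and Wang \cite{NSW1,NSW2} introduced weighted Lyapunov functionals for related models, under conditions involving bounds on the steady state. The recent paper \cite{LM26} continues the study of uniqueness and proves global attractivity of a constant coexistence state for general elliptic operators.

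These works leave open the basic dynamical problem, even for constant coefficients and the Dirichlet condition: \emph{for which $b$ and $c$ must the solutions of \eqref{main} converge, and can the system sustain oscillations?} We solve this problem in every dimension $N\ge2$. The answer is governed by the number
$$
\ka_*:=9+6\sqrt3=19.39\ldots
$$
In the local case, let $\la_1(d,h)$ be the principal eigenvalue of $-d\D-h$, and let $\theta_i$ be the largest nonnegative solution of $d_i\D\theta+\theta(m_i-\theta)=0$.

\begin{thmx}[Global dynamics]\label{thmA}
Assume {\bf(H1)}, {\bf(H2)} and $bc\le\ka_*$. If \eqref{main} has a coexistence state, then every positive solution converges to it uniformly as $t\to\infty$. In particular, it is unique.

In the local case, every positive solution converges uniformly, and its limit is
\begin{enumerate}
\item[(i)] $(0,\theta_2)$, if $\la_1(d_1,m_1-b\theta_2)\ge0$;
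\item[(ii)] $(\theta_1,0)$, if $\la_1(d_2,m_2+c\theta_1)\ge0$;
\item[(iii)] the unique coexistence state, if both eigenvalues are negative.
\end{enumerate}
\end{thmx}

Statements (i) and (ii), and the existence in (iii), are classical. What is new is the convergence to the coexistence state, under a condition that involves neither the habitat nor the dispersal rates. For two competitors, a classification of this kind for $bc\le1$ is due to He and Ni \cite{HN}, and to Bai and Li \cite{BL} for nonlocal dispersal. Their proofs of convergence use an order-preserving structure that \eqref{main} lacks.

Our second result shows that $\ka_*$ cannot be increased.

\begin{thmx}[Stable oscillations above the threshold]\label{thmB}
Let $N\ge2$, and let $b,c>0$ satisfy $bc>\ka_*$. There are a smooth bounded domain $\Om\subset\R^N$ and positive \emph{constants} $d_1,d_2,m_1,m_2$ such that \eqref{main}, with the Dirichlet Laplacian, has
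\begin{enumerate}
\item a positive time-periodic solution that is not a steady state and is exponentially orbitally stable in the sup norm;
\item a linearly unstable coexistence state.
\end{enumerate}
\end{thmx}

Hence, for given $b,c$ and $N\ge2$, the classical Dirichlet model is convergent for all domains and all constants $d_i,m_i$ if and only if $bc\le\ka_*$. The oscillations need no saturation, delay or seasonal forcing.

The habitat in Theorem \ref{thmB} is a ring of chambers. On an interval there is no room for a ring, and there is at most one coexistence state for all $b,c$ \cite[Theorem 7.1]{LM21}. Even so, stability can fail.

\begin{thmx}[Oscillations on an interval]\label{thmC}
Let $\D$ be the Neumann Laplacian on $(0,1)$ and let $b>0$. For every sufficiently large $c$, there are $d_1=d_2>0$ and $m_1,m_2\in C^\infty([0,1])$ for which both conclusions of Theorem \ref{thmB} hold.
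\end{thmx}

The following one-dimensional question is not answered here.

\begin{description}
\item[Open problem] Let $N=1$, let $m_1,m_2$ be constant and let $bc>\ka_*$. Is the coexistence state of the Dirichlet problem stable?
\end{description}

Our use of quotients resembles the method of Vo and Shen \cite{VS}, which has its roots in \cite{BNV}. Having no variational formula for their time-periodic nonlocal operator, they locate its principal eigenvalue by positive test functions. The proof divides one positive function by another and examines the equation of the quotient at an extremum. System \eqref{main} has no variational structure either, but each component of a coexistence state is an exact test function. We use the resulting quotient equations in two ways.

For Theorem \ref{thmA}, we integrate them against an increasing function of the quotient, as in the relative entropy method \cite{MMP}. We choose this function so that the unknown steady state disappears from the coefficients of the reaction terms. The choice is suggested by the cubic estimates of \cite{HN,BL}. What remains is an inequality in two real variables, whose best constant is $\ka_*$. For Theorems \ref{thmB} and \ref{thmC}, we prescribe the test functions, and with them the dispersal of the quotients, and recover the habitat afterwards. Reducing a domain with narrow passages to a graph is an old idea \cite{CdV,Mo}; we prove the version that we need.

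\medskip
\textbf{Organization of the paper.} Section \ref{s2} contains the quotient identity and the cubic inequality, and Section \ref{s3} the proof of Theorem \ref{thmA}. Section \ref{s4} provides a perturbation lemma for periodic orbits. In Section \ref{s5} we construct oscillations on a ring of patches, and in Section \ref{s6} we transfer them to a domain, which proves Theorem \ref{thmB}. Theorem \ref{thmC} is proved in Section \ref{s7}.

\section{Principal eigenfunctions and a cubic inequality}\label{s2}

This section prepares the Lyapunov functional. Suppose that $\phi>0$ solves $d\D\phi+h\phi=0$, with the boundary condition in the local case. Then $\phi$ is a test function on both sides of the sup-inf characterizations in \cite{BNV,VS}, so it is a principal eigenfunction with eigenvalue zero. The identity behind those characterizations is
\begin{equation}\label{quot}
(d\D+h)[\phi w]=d\,\phi\,\D_\phi w,
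\end{equation}
where, in the local and nonlocal cases respectively,
$$
\D_\phi w=\frac{\operatorname{div}(\phi^2\nabla w)}{\phi^2},\qquad
\D_\phi w(x)=\frac1{\phi(x)}\int_\Om J(x-y)\phi(y)[w(y)-w(x)]\,dy .
$$
It is checked by direct substitution. For $s>0$ put
$$
H(s)=\int_1^s\frac{(r-1)|r-1|}{r}\,dr,\qquad\text{so that}\quad H''(s)=|1-s^{-2}|.
$$
The function $H$ is $C^2$ and strictly convex, its minimum is $H(1)=0$, and $H(0^+)=\infty$. Define, in the two cases,
\begin{align*}
\I_\phi[w]&=\int_\Om\phi^2H''(w)|\nabla w|^2,\\
\I_\phi[w]&=\frac12\iint_{\Om\times\Om}J(x-y)\phi(x)\phi(y)\,[w(x)-w(y)]\,[H'(w(x))-H'(w(y))]\,dx\,dy .
\end{align*}
Then $\I_\phi[w]\ge0$. If it vanishes, then $H'(w)$ is locally constant, and so $w$ is constant.

\begin{lemma}\label{entropy}
Let $u$ be a positive classical solution of $u_t=d\D u+(h+k(t,x))u$, and let $w=u/\phi$. Then, for $t>0$,
$$
\frac{d}{dt}\int_\Om\phi^2H(w)=-d\,\I_\phi[w]+\int_\Om k\,(u-\phi)|u-\phi| .
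$$
\end{lemma}

\begin{proof}
By \eqref{quot}, $w_t=d\D_\phi w+kw$. Multiply by $\phi^2H'(w)$ and note that
$$
\phi^2wH'(w)=(u-\phi)|u-\phi|.
$$
Then integrate by parts, or use the symmetry of $J$. In the Dirichlet case, Hopf's lemma keeps $w$ between positive constants, locally in $t>0$. Hence $\phi\nabla w=\nabla u-w\nabla\phi$ is bounded, and the flux $H'(w)\phi^2\nabla w$ tends to zero at $\partial\Om$. This justifies the integration by parts.
\end{proof}

Set $s_*=1+\sqrt3$. Since $3s_*^2=3+\ka_*$ and $s_*^3=1+\ka_*$, we have for all $s$ and $\ka$
\begin{equation}\label{poly}
s^3-3s+2-\ka(s-2)=(s-s_*)^2(s+2s_*)+(\ka_*-\ka)(s-2).
\end{equation}

\begin{lemma}\label{cubic}
If $bc\le\ka_*$, then
$$
\Q(p,q):=c^{3/2}p|p|(p+bq)+b^{3/2}q|q|(q-cp)\ge0\quad\text{on }\R^2,
$$
and the zeros of $\Q$ lie on finitely many rays from the origin.
\end{lemma}

\begin{proof}
With $X=\sqrt c\,p$ and $Y=\sqrt b\,q$,
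$$
\Q=|X|^3+|Y|^3+\sqrt{bc}\,XY(|X|-|Y|).
$$
The case $XY=0$ is clear. Otherwise let $s=|X/Y|+|Y/X|\ge2$. Then
$$
(|X|^3+|Y|^3)^2-bc\,X^2Y^2(|X|-|Y|)^2=|XY|^3\big[s^3-3s+2-bc\,(s-2)\big].
$$
By \eqref{poly}, the bracket is nonnegative and can vanish only at $s=s_*$.
\end{proof}

\section{Global dynamics}\label{s3}

We now prove Theorem \ref{thmA}. Let $bc\le\ka_*$ and let $(u^*,v^*)$ be a coexistence state. For a positive solution write
$$
w=\frac u{u^*},\qquad z=\frac v{v^*},\qquad p=u-u^*,\qquad q=v-v^* .
$$
By \eqref{quot}, system \eqref{main} becomes
\begin{equation}\label{wz}
w_t=d_1\D_{u^*}w-(p+bq)w,\qquad z_t=d_2\D_{v^*}z+(cp-q)z .
\end{equation}
Let $\mathcal V=c^{3/2}(u^*)^2H(w)+b^{3/2}(v^*)^2H(z)$ and $V=\int_\Om\mathcal V$. Lemmas \ref{entropy} and \ref{cubic} give
\begin{equation}\label{lyap}
\frac{dV}{dt}=-c^{3/2}d_1\I_{u^*}[w]-b^{3/2}d_2\I_{v^*}[z]-\int_\Om\Q(p,q)\le0,\qquad t>0.
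\end{equation}

\begin{lemma}\label{rigid}
A positive solution along which $V$ is constant for $t>0$ equals $(u^*,v^*)$.
\end{lemma}

\begin{proof}
All three terms in \eqref{lyap} vanish. So $w,z$ depend only on $t$, and $\Q(p,q)\equiv0$. Applying Lemma \ref{cubic} at one point of $\Om$, we see that $(w-1,z-1)$ stays on finitely many rays from the origin. Now $V$ is a positive combination of $H(w)$ and $H(z)$, so it increases strictly along each ray. Therefore $(w,z)$ takes finitely many values, and by continuity it is constant. Then \eqref{wz} gives $p+bq=cp-q=0$, that is, $p=q=0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmA}}]
\emph{Step 1: the local case.} By parabolic estimates, the orbit for $t\ge1$ is precompact in $C^1(\ol\Om)^2$. Suppose that $(u,v)(t_n)\to(\bar u_0,\bar v_0)$ with $t_n\to\infty$. By Fatou's lemma and $H(0^+)=\infty$, neither $\bar u_0$ nor $\bar v_0$ is identically zero. So they generate a positive solution $(\bar u,\bar v)$.

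For each $t>0$ we have $(u,v)(t_n+t)\to(\bar u,\bar v)(t)$ in $C^1$. The quotients therefore converge uniformly to functions lying between positive constants; in the Dirichlet case this uses Hopf's lemma. Thus, along $(\bar u,\bar v)$, the functional $V$ equals its limit along $(u,v)$. Lemma \ref{rigid} yields $(\bar u_0,\bar v_0)=(u^*,v^*)$.

\emph{Step 2: the nonlocal case.} Write $J*u=\int_\Om J(\cdot-y)u(y)\,dy$. Since $V$ is bounded for $t\ge1$, the measure of $\{u(t)\le\ep\}$ tends to zero with $\ep$, uniformly in $t\ge1$. As $\min_{\ol\Om}J*1>0$, it follows that $J*u\ge c_0>0$. Hence $u_t\ge d_1c_0-Cu$. The same holds for $v$, so $w$ and $z$ stay in a compact subinterval of $(0,\infty)$ for $t\ge1$.

The time derivatives are bounded. So $\I_{u^*}[w]$ is Lipschitz in $t$, and being integrable by \eqref{lyap}, it tends to zero. On the range of $w$ we have $H''(s)\ge C^{-1}|s-1|$, and therefore
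$$
(s-s')(H'(s)-H'(s'))\ge(4C)^{-1}|s-s'|^3.
$$
Jensen's inequality now gives $w-(J*w)/(J*1)\to0$ in $L^3(\Om)$, and likewise for $z$. The functions $(J*w)/(J*1)$ are equicontinuous. Hence each sequence $t_n\to\infty$ has a subsequence along which $(u,v)(t_n)$ converges in $L^3$ to a continuous positive pair.

By Gronwall's inequality, uniformly bounded solutions depend continuously on their data in $L^3$. Also, $V$ is $L^3$-continuous on pairs lying between fixed positive constants. As in Step 1, we conclude that $(u,v)\to(u^*,v^*)$ in $L^3$.

Consequently,
$$
\D_{u^*}w=\frac{J*u^*}{u^*}\,(1-w)+o(1)\quad\text{uniformly on }\ol\Om,
$$
and similarly for $z$. Using \eqref{wz}, $\Q\ge0$ and $(s-1)H'(s)\ge H(s)$, we obtain $\mathcal V_t\le-c_1\mathcal V+o(1)$ uniformly on $\ol\Om$, with $c_1>0$. So $\mathcal V\to0$ uniformly, as required.

\emph{Step 3: the classification.} In case (iii) a coexistence state exists \cite{Da,LM21}, and Step 1 applies. For the other cases we recall the scalar theory \cite{CC}. Positive solutions of $u_t=d\D u+u(h-u)$ converge uniformly to the largest nonnegative steady state $\theta(d,h)$. This state depends continuously on $h$, and it is zero exactly when $\la_1(d,h)\ge0$. The comparisons below are uniform in $x$ and hold for every $\ep>0$.

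In case (i), $\liminf v\ge\theta_2$. So $\limsup u\le\theta(d_1,m_1-b\theta_2+\ep)$, and $u\to0$. Then $\limsup v\le\theta(d_2,m_2+\ep)$, and $v\to\theta_2$.

In case (ii), $\limsup u\le\theta_1$. So $\limsup v\le\theta(d_2,m_2+c\theta_1+\ep)$, and $v\to0$. Then $\liminf u\ge\theta(d_1,m_1-\ep)$, and $u\to\theta_1$.
\end{proof}

\section{Persistence of oscillations}\label{s4}

Our examples arise from successive singular limits, and one lemma handles all of them.

\begin{definition}
An autonomous system is \emph{oscillatory} if it has
\begin{itemize}
\item a nonconstant periodic orbit that is exponentially orbitally stable, and
\item an equilibrium whose linearization has an eigenvalue with positive real part and does not have the eigenvalue zero.
\end{itemize}
It is \emph{positively oscillatory} if both can be chosen with positive components.
\end{definition}

For an ODE, the first condition says that the nontrivial Floquet multipliers lie in the open unit disc. We use the Hopf theorem in the following form \cite{Ku}. Suppose that a simple pair of eigenvalues of an equilibrium crosses the imaginary axis transversally at $\pm i\nu\ne0$, while all other eigenvalues have negative real part. Suppose that the normal form on the center manifold, $\dot z=i\nu z+c_1z^2\bar z+\cdots$, has $\re c_1<0$. Then, just after the equilibrium loses stability, the system is oscillatory, with a cycle close to the equilibrium.

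Consider, for $x\in\R^k$ and $y$ in a Banach space $Y_\ep$, the system
\begin{equation}\label{sf}
\dot x=f_\ep(x,y),\qquad \dot y=B_\ep y+g_\ep(x,y).
\end{equation}
The next lemma is of a standard type \cite{Fe,He}. We include a proof because our spaces vary with $\ep$.

\begin{lemma}\label{persist}
Assume the following, with $M$ independent of $\ep$.
\begin{enumerate}
\item[(a)] $B_\ep$ generates a $C_0$-semigroup with $\|e^{tB_\ep}\|\le Me^{-\gamma_\ep t}$, and $\gamma_\ep\to\infty$ as $\ep\to0$.
\item[(b)] $f_\ep,g_\ep$ are polynomial maps of degree at most two, with coefficients of norm at most $M$.
\item[(c)] $f_\ep(\cdot,0)\to f$, and $\dot x=f(x)$ is oscillatory, with cycle $\Gamma$ and equilibrium $\bar x$.
\end{enumerate}
Then \eqref{sf} is oscillatory for small $\ep$, with a cycle tending to $\Gamma\times\{0\}$ and an equilibrium tending to $(\bar x,0)$.
\end{lemma}

\begin{proof}
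\emph{The equilibrium.} For $\re\sigma\ge0$ we have $\|(\sigma-B_\ep)^{-1}\|\le M/\gamma_\ep$. By contraction, $y=-B_\ep^{-1}g_\ep(x,y)$ has a solution $y_\ep(x)$ that tends to zero in $C^1$ near $\bar x$. So $f_\ep(x,y_\ep(x))$ has a zero tending to $\bar x$. At this equilibrium, a number $\sigma$ with $\re\sigma\ge0$ is an eigenvalue exactly when
$$
\det\big[\sigma-D_xf_\ep-D_yf_\ep(\sigma-B_\ep-D_yg_\ep)^{-1}D_xg_\ep\big]=0 .
$$
The left side converges locally uniformly to $\det(\sigma-Df(\bar x))$. So it is nonzero at $0$, and by Hurwitz's theorem it has a zero with $\re\sigma>0$.

\emph{The cycle.} Let $\varphi_t$ be the flow of $f$, let $T$ be the period of $\Gamma$, and let $\Sigma$ be a hyperplane transversal to $\Gamma$ at a point $x_*$. For a suitable norm, the return map $\PP$ satisfies $\|D\PP\|\le\vartheta<1$ on a small closed ball $S\subset\Sigma$ centered at $x_*$. Use the norm $|x|+\|y\|$, and put
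$$
\K=S\times\{\|y\|\le1\},\qquad \ell(t)=e^{-\gamma_\ep t}+\gamma_\ep^{-1}.
$$
Note that $\int_0^{4T}\ell\to0$. Apply variation of constants to $y$ and then Gronwall's inequality to $x$, first in \eqref{sf} and then in its variational equation. This gives
\begin{equation}\label{est}
\begin{gathered}
\|y(t)\|+\|D_\xi y(t)\|\le C\ell(t),\\
|x(t)-\varphi_t(x_0)|+\|D_\xi[x(t)-\varphi_t(x_0)]\|=o(1),
\end{gathered}
\end{equation}
uniformly for $t\in[0,4T]$ and for data $\xi=(x_0,y_0)$ within a small fixed distance of $\K$. By the first equation of \eqref{sf}, also $\dot x(t)-f(\varphi_t(x_0))=o(1)$ for $t\ge T/2$.

By the implicit function theorem, the return time to $\Sigma\times Y_\ep$ near $T$ is a $C^1$ function on $\K$ with uniformly bounded derivative. The $x$-component of the return map $\PP_\ep$ tends to $\PP(x_0)$ in $C^1$, and its $y$-component tends to zero uniformly. In particular, $\PP_\ep\K\subset\K$.

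Let $\K_0$ be the closed set of data in $\K$ for which $\|y(h)-y(0)\|\le C_0h$ for all $h\in[0,T]$. We fix $C_0>0$, independent of $\ep$, so that $S\times\{0\}\subset\K_0$. For $\xi\in\K_0$, compare the solution with its small time shifts, using the bound on $D_\xi y$ in \eqref{est}. This shows that $y$ is Lipschitz on $[T/2,3T]$ with constant $o(1)$. Hence $\PP_\ep\K_0\subset\K_0$.

If $\xi\in\K_0$ and $\tilde\xi\in\K$ have return times $\tau$ and $\tilde\tau$, then
$$
\|\tilde y(\tilde\tau)-y(\tau)\|\le\|\tilde y(\tilde\tau)-y(\tilde\tau)\|+\|y(\tilde\tau)-y(\tau)\|=o(1)\|\tilde\xi-\xi\| .
$$
Thus $\|\PP_\ep\tilde\xi-\PP_\ep\xi\|\le(\vartheta+o(1))\|\tilde\xi-\xi\|$. So $\PP_\ep$ has a fixed point in $\K_0$, which attracts all of $\K$ geometrically and tends to $(x_*,0)$. Its orbit is the required cycle.
\end{proof}

The case $Y_\ep=\{0\}$ covers regular perturbations of quadratic ODEs.

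\section{Oscillations on a ring of patches}\label{s5}

Here we prove a discrete version of Theorem \ref{thmB}. A \emph{ring} consists of $K\ge3$ cyclically ordered patches, with sizes $\omega_i>0$ and conductances $k_{ij}=k_{ji}>0$ between neighbors $i\sim j$. Put
$$
(Lu)_i=\frac1{\omega_i}\sum_{j\sim i}k_{ij}(u_j-u_i).
$$
Vectors are multiplied componentwise. For $e\in\R^K$, consider
\begin{equation}\label{patch}
\dot u=d_1(L-e)u+u(r_1-u-bv),\qquad \dot v=d_2(L-e)v+v(r_2+cu-v).
\end{equation}
The operator $L-e$ is the same for both species, because it will come from the shape of the domain.

\begin{proposition}\label{ring}
If $\ka:=bc>\ka_*$, then \eqref{patch} is positively oscillatory for some ring, some $e$ and some positive numbers $d_1,d_2,r_1,r_2$.
\end{proposition}

We begin with a cyclic system of May--Leonard type \cite{ML}. For $\rho>1$ and $x=(x_j)_{j\in\Z/n\Z}$, let
$$
(Ax)_j=(\rho^3+\rho^{-3}+2+2\ka)x_j+\ka\rho\,x_{j-1}+\ka\rho^{-1}x_{j+1}.
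$$

\begin{lemma}\label{cyclic}
If $\ka>\ka_*$, then $\dot x=-x\,A(x-1)$ is positively oscillatory for some $n$ and $\rho$.
\end{lemma}

\begin{proof}
Let $n\ge5$ be odd and put $s=\rho+\rho^{-1}$. For $\zeta^n=1$, the vector $(\zeta^j)_j$ is an eigenvector of $A$. Its eigenvalue $a(\zeta)$ satisfies
$$
\re a(\zeta)=s^3-3s+2+2\ka+\ka s\re\zeta,\qquad
\operatorname{Im}a(\zeta)=-\ka(\rho-\rho^{-1})\operatorname{Im}\zeta .
$$
The real part is smallest exactly at $\zeta_0=-e^{i\pi/n}$ and $\bar\zeta_0$. Call this value $\mu(s)$. Then $\mu(2)>0$, while \eqref{poly} gives
$$
\mu(s_*)=(\ka_*-\ka)(s_*-2)+\ka s_*\big(1-\cos(\pi/n)\big)<0
$$
for large $n$. Fix such an $n$. Since $\mu$ is convex, it has a zero $s_0\in(2,s_*)$ with $\mu'(s_0)<0$. At $s=s_0$ we have $-a(\zeta_0)=i\nu\ne0$, and the spectral hypotheses of the Hopf theorem hold at the equilibrium $x=1$.

To find $c_1$, put $X=\log x$, so that $\dot X=-A(X+X^2/2+X^3/6+\cdots)$. Substitute
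$$
X_j=2\re\big(z\zeta_0^j+h_2z^2\zeta_0^{2j}\big)+h_0|z|^2+O(|z|^3),\qquad \dot z=i\nu z+c_1z^2\bar z+\cdots .
$$
Write $a_2=a(\zeta_0^2)$. The terms in $|z|^2$, the terms in $z^2$, and the $\zeta_0$-mode of the terms in $z^2\bar z$ give
$$
h_0=-1,\qquad 2i\nu h_2=-a_2\big(h_2+\tfrac12\big),\qquad c_1=i\nu\big(h_0+h_2+\tfrac12\big).
$$
Hence $c_1=-i\nu-\nu^2/(a_2+2i\nu)$. Since $\zeta_0^2\notin\{\zeta_0,\bar\zeta_0\}$, we have $\re a_2>0$, and so $\re c_1<0$. It remains to take $s$ slightly larger than $s_0$.
\end{proof}

Next we obtain this system from an equation for the prey alone. Let $G=(I-L)^{-1}$. By the discrete maximum principle, $G$ has nonnegative entries and its rows sum to one.

\begin{lemma}\label{prey}
If $\ka>\ka_*$, there are a ring, $D>0$ and $m\in\R^K$ such that
\begin{equation}\label{U}
\dot U=DLU+U(m-U-\ka GU)
\end{equation}
is positively oscillatory.
\end{lemma}

\begin{proof}
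Take $n,\rho$ from Lemma \ref{cyclic}. Use $3n$ patches, in the cyclic order $R_1,P_1,Q_1,\dots,R_n,P_n,Q_n$. Prescribe the sizes and a positive test vector $\phi$ by
$$
\begin{array}{c|ccc}
&R_j&P_j&Q_j\\ \hline
\omega&\ep&1&\rho^3\\
\phi&\ep^4&\rho^2&1
\end{array}
$$
Give the edges $P_jQ_j$ conductance $\ep$ and all other edges conductance $\ep^{-1}$. Set
$$
D=\ep^{-2},\qquad m=(I+\ka G)\phi-DL\phi/\phi .
$$
As in \eqref{quot}, the quotient $w=U/\phi$ solves
\begin{equation}\label{wpatch}
\dot w_i=\sum_{l\sim i}\frac{Dk_{il}\phi_l}{\omega_i\phi_i}(w_l-w_i)-w_i\big[(I+\ka G)(\phi(w-1))\big]_i .
\end{equation}
We show that, as $\ep\to0$, the matrix $G$ averages over the groups $\{Q_{j-1},R_j,P_j\}$, whereas $w$ becomes constant on the pairs $\{P_j,Q_j\}$.

Let $Z=GF$ with $|F|_\infty\le1$. Then $Z$ and $LZ=Z-F$ are bounded. The equations at $Q_{j-1}$ and $P_j$ show that $Z$ varies by $O(\ep)$ on $\{Q_{j-1},R_j,P_j\}$. Summing the equations over this group with weights $\omega$ gives
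\begin{equation}\label{Glim}
GF=\frac{\rho^3F_{Q_{j-1}}+F_{P_j}}{1+\rho^3}+O(\ep)\quad\text{on }\{Q_{j-1},R_j,P_j\}.
\end{equation}

Up to linear terms with coefficients $O(\ep)$, the sum in \eqref{wpatch} equals
\begin{align*}
&\ep^{-1}\rho^{-2}(w_{Q_j}-w_{P_j})&&\text{at }P_j,\\
&\ep^{-1}\rho^{-1}(w_{P_j}-w_{Q_j})&&\text{at }Q_j,\\
&\ep^{-8}\big[w_{Q_{j-1}}+\rho^2w_{P_j}-(1+\rho^2)w_{R_j}\big]&&\text{at }R_j.
\end{align*}
Introduce the coordinates, independent of $\ep$,
$$
x_j=\frac{\rho w_{P_j}+w_{Q_j}}{1+\rho},\qquad y_j=w_{P_j}-w_{Q_j},\qquad
\hat y_j=w_{R_j}-\frac{w_{Q_{j-1}}+\rho^2w_{P_j}}{1+\rho^2}.
$$
The large terms contribute nothing to $\dot x$. On $(y,\hat y)$ they form the triangular linear system
$$
\dot y=-\gamma_\ep y,\qquad \dot{\hat y}=-\ep^{-8}(1+\rho^2)\hat y+O(\ep^{-1})y,\qquad \gamma_\ep=\frac{\rho^{-1}+\rho^{-2}}{\ep},
$$
which satisfies condition (a) of Lemma \ref{persist}. All other terms satisfy (b).

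Put $\xi=x-1$. By \eqref{Glim}, the equation for $x$ at $y=\hat y=0$ tends to
\begin{align*}
\dot x_j&=-\frac{x_j}{1+\rho}\Big[\rho\Big(\rho^2\xi_j+\ka\frac{\rho^3\xi_{j-1}+\rho^2\xi_j}{1+\rho^3}\Big)+\xi_j+\ka\frac{\rho^3\xi_j+\rho^2\xi_{j+1}}{1+\rho^3}\Big]\\
&=-\frac{\rho^3}{(1+\rho)(1+\rho^3)}\,x_j(A\xi)_j .
\end{align*}
So (c) holds by Lemma \ref{cyclic}. When $y=\hat y=0$, each $w_i$ is a convex combination of the $x_j$. Hence the cycle and the equilibrium given by Lemma \ref{persist} are positive for small $\ep$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{ring}}]
Fix the ring, $D$ and $m$ of Lemma \ref{prey}, and let $\bar e=b^{-1}(I-L)m$. For small $\eta>0$, take
$$
d_1=\eta D,\qquad d_2=1,\qquad r_1=b,\qquad r_2=1,\qquad e=\eta\bar e .
$$
Write $u=\eta U$ and $v=1+\eta Z$. In the time variable $\eta t$, system \eqref{patch} reads
$$
\dot U=D(L-\eta\bar e)U-U(U+bZ),\qquad \eta\dot Z=LZ+(1+\eta Z)(cU-Z-\bar e).
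$$
The variable $y=Z-G(cU-\bar e)$ satisfies
$$
\dot y=\eta^{-1}(L-I)y+Z(cU-Z-\bar e)-cG\dot U,
$$
and $\|e^{t(L-I)/\eta}\|_\infty\le e^{-t/\eta}$. At $y=0$, the equation for $U$ tends to \eqref{U} as $\eta\to0$, because $bG\bar e=m$. So Lemma \ref{persist} applies. On the resulting cycle and equilibrium, $U$ is positive and $Z$ is bounded. Hence $u,v>0$ for small $\eta$.
\end{proof}

\section{Effects of the domain}\label{s6}

In this section the ring of Proposition \ref{ring} is realized by rooms connected through small doors. The matrix
$$
\mathsf M=\omega^{1/2}(e-L)\,\omega^{-1/2}
$$
is symmetric. Its off-diagonal entries are negative for neighbors and zero otherwise. Functions on a domain are extended by zero.

\begin{proposition}\label{rooms}
Let $N\ge2$. There are constants $E,\gamma,\Lambda>0$, disjoint open boxes $O_1,\dots,O_K\subset\R^N$ whose positive $L^2$-normalized Dirichlet eigenfunctions satisfy $\int\varphi_i^3=\Lambda\omega_i^{-1/2}$, and smooth domains $\Om_\de$ in a fixed ball, with the following properties as $\de\to0$.
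\begin{enumerate}
\item $|\Om_\de\setminus\bigcup_iO_i|\to0$.
\item The Dirichlet operator $T_\de=-\Delta-E$ on $\Om_\de$ has an invariant subspace $\HH_\de$ with an orthonormal basis $\Phi_1,\dots,\Phi_K$ such that
$$
\Phi_i\to\varphi_i\ \text{ in }L^2,\qquad \de^{-2}\langle T_\de\Phi_i,\Phi_j\rangle\to\mathsf M_{ij}.
$$
\item $T_\de\ge\gamma$ on $\HH_\de^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first take $N=2$ and postpone the smoothness of the boundary.

\emph{Step 1: the domain.} Fix $E>2\pi^2/\min_i\omega_i$. For each $i$ there is a rectangle $O_i$ with area $\omega_i$ and first Dirichlet eigenvalue $E$. Its eigenfunction is a product of sines, so $\int\varphi_i^3$ is a universal multiple of $\omega_i^{-1/2}$.

Let $l_i$ be the horizontal side of $O_i$, and let $S_j=l_1+\dots+l_j$. Choose $1\le j<K$ with
$$
S_j-l_j/2\le S_K/2<S_j+l_{j+1}/2 .
$$
Starting at the origin and moving to the right, place $O_1,\dots,O_j$ side by side on the upper side of the horizontal axis, and $O_K,\dots,O_{j+1}$ on its lower side. Then shift the lower row slightly to the right. By the choice of $j$, the rooms $O_j$ and $O_{j+1}$ share a segment of wall, and so does every other pair of neighbors in the ring.

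For each pair $i\sim j$, pick an interior point $z_{ij}=z_{ji}$ of the common wall. Let $\alpha_{ij}=|\nabla\varphi_i(z_{ij})|>0$, computed from inside $O_i$. Define $a_{ij}=a_{ji}>0$ and $\beta_i$ by
\begin{equation}\label{tune}
\frac\pi4a_{ij}^2\alpha_{ij}\alpha_{ji}=-\mathsf M_{ij},\qquad
\beta_i=\mathsf M_{ii}+\frac\pi4\sum_{j\sim i}a_{ij}^2\alpha_{ij}^2 .
\end{equation}
Move the outer horizontal wall of $O_i$ by $O(\de^2)$ so that its first eigenvalue becomes $E+\de^2\beta_i$. Call the new normalized eigenfunction $\varphi_i^\de$. The door $\Gamma_{ij}$ is the open segment of wall with center $z_{ij}$ and half-length $a_{ij}\de$. Let $\Om_\de$ be the union of the modified rooms and the doors. It is open and connected, and (1) holds.

\emph{Step 2: approximate eigenfunctions.} Let $\q(f,g)=\int(\nabla f\cdot\nabla g-Efg)$ on $H_0^1(\Om_\de)$. Green's formula in the $i$-th room gives
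\begin{equation}\label{green1}
\q(\varphi_i^\de,f)=\de^2\beta_i\int\varphi_i^\de f-\sum_{j\sim i}\int_{\Gamma_{ij}}(\alpha_{ij}+O(\de))f .
\end{equation}

Near $z_{ij}$, use a complex coordinate $\zeta$ centered at $z_{ij}$ in which the wall is real. With $a=a_{ij}\de$ and the principal square root, put
$$
W=\re\sqrt{a^2-\zeta^2}-|\operatorname{Im}\zeta| .
$$
This function is continuous, even in $\operatorname{Im}\zeta$ and locally in $H^1$. It equals $\sqrt{a^2-\zeta^2}$ on the door and vanishes on the rest of the real axis. Off that part of the axis the first term is harmonic, so there $-\Delta W$ is twice the length measure on the door. In the upper half-plane,
$$
W=\re\frac{a^2}{\sqrt{a^2-\zeta^2}-i\zeta}.
$$
Hence $|W|\le Ca^2/(a+|\zeta|)$, and $|\nabla W|\le Ca^2$ at a fixed distance from $z_{ij}$.

Let $W_{ij}=W_{ji}$ be $W$ times a fixed smooth cutoff that equals one near $z_{ij}$. We take the cutoffs with disjoint supports, each meeting only the two rooms concerned. Then $W_{ij}\in H_0^1(\Om_\de)$, and
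\begin{equation}\label{green2}
\q(W_{ij},f)=2\int_{\Gamma_{ij}}f+\int F_{ij}f,\qquad \|F_{ij}\|_2+\|W_{ij}\|_2\le C\de^2|\log\de|^{1/2}.
\end{equation}

Define $\psi_i=\varphi_i^\de+\frac12\sum_{j\sim i}\alpha_{ij}W_{ij}$. The leading door terms of \eqref{green1} and \eqref{green2} cancel in $\q(\psi_i,f)$. The trace theorem on a line gives $\int_{\Gamma_{ij}}|f|\le C\de^{1/2}\|f\|_{H^1}$, and so
\begin{equation}\label{res}
|\q(\psi_i,f)|\le C\de^{3/2}\|f\|_{H^1}.
\end{equation}
Since $\int_{\Gamma_{ij}}W_{ij}=\pi a^2/2$, the same formulas yield
$$
\q(\varphi_i^\de,W_{ij})=-\frac\pi2\alpha_{ij}a_{ij}^2\de^2+o(\de^2),\qquad
\q(W_{ij},W_{ij})=\pi a_{ij}^2\de^2+o(\de^2).
$$
Therefore, for $f=\sum_i\xi_i\psi_i$,
\begin{equation}\label{form}
\de^{-2}\q(f,f)\to\sum_i\beta_i\xi_i^2-\frac\pi4\sum_{\text{doors }\{i,j\}}a_{ij}^2(\alpha_{ij}\xi_i+\alpha_{ji}\xi_j)^2=\sum_{i,j}\mathsf M_{ij}\xi_i\xi_j,
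\end{equation}
where the last equality is \eqref{tune}.

\emph{Step 3: the spectral gap.} We claim that there is $\gamma>0$ such that, for small $\de$, $\q(f,f)\ge2\gamma\|f\|_2^2$ whenever $f\perp\varphi_1,\dots,\varphi_K$. Otherwise there are such $f_\de$, along a sequence $\de\to0$, with $\|f_\de\|_2=1$ and $\limsup\q(f_\de,f_\de)\le0$. A subsequence converges weakly in $H^1(\R^2)$ and strongly in $L^2$. The limit $f$ vanishes outside the rooms and has zero trace on their walls, so it lies in $H_0^1$ of each room. It is nonzero, orthogonal to every $\varphi_i$, and satisfies $\q(f,f)\le0$. This is impossible, since $E$ is the simple first eigenvalue of each room.

Let $\HH_\de$ be spanned by the first $K$ eigenfunctions of $T_\de$, and let $\Pi$ be the orthogonal projection onto it. By the claim and the min-max principle, $T_\de\ge2\gamma$ on $\HH_\de^\perp$. So $\q$ is uniformly $H^1$-coercive there.

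For $f_i=(I-\Pi)\psi_i$ we have $\q(f_i,f_i)=\q(\psi_i,f_i)$, and \eqref{res} gives $\|f_i\|_{H^1}=O(\de^{3/2})$. Hence $\Pi\psi_i\to\varphi_i$ in $L^2$, and by \eqref{form},
$$
\q(\Pi\psi_i,\Pi\psi_j)=\q(\psi_i,\psi_j)-\q(f_i,f_j)=\de^2\mathsf M_{ij}+o(\de^2).
$$
Orthonormalizing the $\Pi\psi_i$ changes them by a matrix $I+o(1)$. This proves (2) and (3).

\emph{Step 4: higher dimensions and smoothing.} If $N>2$, multiply all sets by the cube $(0,1)^{N-2}$ and all functions by its normalized first eigenfunction. Add $(N-2)\pi^2$ to $E$, and decrease $\gamma$ so that $2\gamma\le3\pi^2$. Properties (1)--(3) are preserved, with a new $\Lambda$.

Finally, for fixed $\de$, exhaust $\Om_\de$ by an increasing sequence of smooth domains. Their Dirichlet resolvents converge in norm on $L^2$ to that of $\Om_\de$; see \cite{Dn}. So the eigenvalues converge, and the operators $\Pi$ and $T_\de\Pi$ converge in norm. We replace $\Om_\de$ by a member of the sequence for which the errors in these operators and in the first $K+1$ eigenvalues are less than $\de^3$.
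\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmB}}]
Take the data of Propositions \ref{ring} and \ref{rooms}. On $\Om_\de$, choose the constants $m_i=d_iE+\de^2r_i$. Put $(u,v)=\de^2(\tilde u,\tilde v)$ and $\tau=\de^2t$. Then \eqref{main} becomes
\begin{equation}\label{scaled}
\begin{cases}
\tilde u_\tau=-d_1\de^{-2}T_\de\tilde u+\tilde u(r_1-\tilde u-b\tilde v),\\
\tilde v_\tau=-d_2\de^{-2}T_\de\tilde v+\tilde v(r_2+c\tilde u-\tilde v).
\end{cases}
\end{equation}
We work in the space $C_0$ of continuous functions vanishing on $\partial\Om_\de$.

The Dirichlet heat kernel is bounded by that of $\R^N$. So, uniformly in $\de$,
$$
\|e^{-tT_\de}\|_{L^\infty\to L^\infty}\le e^{Et},\qquad \|e^{-T_\de}\|_{L^2\to L^\infty}\le C .
$$
Together with Proposition \ref{rooms}(3), these bounds give $\|e^{-tT_\de}\|\le Me^{-\gamma t}$ on $C_0\cap\HH_\de^\perp$. They also show that $\Phi_i=e^{-T_\de}(e^{T_\de}\Phi_i)$ is uniformly bounded. Hence $\Pi$ is uniformly bounded on $C_0$. Moreover, $\int\Phi_i\Phi_j\Phi_l$ tends to $\Lambda\omega_i^{-1/2}$ if $i=j=l$, and to zero otherwise.

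Take $y=((I-\Pi)\tilde u,(I-\Pi)\tilde v)$ as the fast variable, and
$$
u_i=\Lambda\omega_i^{-1/2}\langle\tilde u,\Phi_i\rangle,\qquad v_i=\Lambda\omega_i^{-1/2}\langle\tilde v,\Phi_i\rangle
$$
as the slow ones. Then \eqref{scaled} has the form \eqref{sf}, and conditions (a) and (b) hold. Since $\omega^{-1/2}\mathsf M\,\omega^{1/2}=e-L$, the slow equations at $y=0$ tend to \eqref{patch}. By Lemma \ref{persist}, \eqref{scaled} is oscillatory for small $\de$.

It remains to prove positivity. On the cycle, the $u_i$ are bounded below by a positive constant, and
$$
\tilde u-\Lambda^{-1}\sum_i\omega_i^{1/2}u_i\varphi_i\to0\quad\text{in }L^2,\text{ uniformly in }\tau .
$$
With Proposition \ref{rooms}(1), this shows that the measure of $\{\tilde u(\tau)<0\}$ tends to zero uniformly in $\tau$. By the Faber--Krahn inequality, the negative part satisfies $\|\nabla\tilde u^-\|_2^2\ge(E+1)\|\tilde u^-\|_2^2$ for small $\de$. Testing \eqref{scaled} with $\tilde u^-$ gives
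$$
\frac12\frac d{d\tau}\|\tilde u^-\|_2^2\le(C-d_1\de^{-2})\|\tilde u^-\|_2^2 .
$$
For small $\de$, periodicity forces $\tilde u^-=0$. The strong maximum principle then gives $\tilde u>0$. The same argument applies to $\tilde v$ and to the equilibrium.
\end{proof}

\section{Oscillations on an interval}\label{s7}

In this last section we prove Theorem \ref{thmC} by prescribing the coexistence state. Let $\phi,\psi$ be smooth and positive on $[0,1]$, and constant near the endpoints. Given $d_1=d_2=d$, set
$$
m_1=\phi+b\psi-d\phi''/\phi,\qquad m_2=\psi-c\phi-d\psi''/\psi .
$$
Then $(\phi,\psi)$ is a coexistence state, and by \eqref{quot} the quotients solve
\begin{equation}\label{1d}
\begin{cases}
w_t=d\D_\phi w-w\,[\phi(w-1)+b\psi(z-1)],\\
z_t=d\D_\psi z+z\,[c\phi(w-1)-\psi(z-1)],
\end{cases}
\end{equation}
with Neumann conditions. We reduce this system to the logistic equation with a distributed delay, whose oscillations are classical \cite{Cu}.

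\begin{lemma}\label{delay}
For $r$ slightly larger than $2$, the system
\begin{equation}\label{three}
\dot w_1=-w_1Z,\qquad\dot w_2=w_1-w_2,\qquad\dot Z=r(w_2-1)-Z
\end{equation}
is oscillatory, with equilibrium $(1,1,0)$ and a cycle close to it.
\end{lemma}

\begin{proof}
With $X=\log w_1$, the system is equivalent to
$$
X'''+2X''+X'+r(e^X-1)=0.
$$
At $r=2$ the characteristic polynomial is $\chi(\sigma)=(\sigma+2)(\sigma^2+1)$. The root $i$ moves with velocity $-1/\chi'(i)=(1+2i)/10$ as $r$ increases. Expanding $X=2\re(z+h_2z^2)+h_0|z|^2+\cdots$ as in Lemma \ref{cyclic}, we find
$$
h_0=-1,\qquad h_2=-\frac1{\chi(2i)}=\frac{1-i}{12},\qquad
c_1=-\frac{2\,(h_0+h_2+\frac12)}{\chi'(i)}=-\frac{3+11i}{60}.
$$
So the Hopf theorem applies.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmC}}]
\emph{Step 1: two patches.} Fix $r$ as in Lemma \ref{delay}, and let $\ep=(r/(bc))^{1/4}$. Choose $x_0\in(0,1)$ with $x_0/(1-x_0)=\ep^7$. Consider the step functions whose values on $(0,x_0)$ and $(x_0,1)$ are
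$$
(\phi_1,\phi_2)=(\ep,\ep^5),\qquad(\psi_1,\psi_2)=(\ep^{-1},1).
$$
After normalization, the measures $\phi^2dx$ and $\psi^2dx$ give the two intervals the masses
$$
(p_1,p_2)=\frac{(1,\ep)}{1+\ep},\qquad(q_1,q_2)=\frac{(\ep^5,1)}{1+\ep^5}.
$$
Consider the system
\begin{equation}\label{two}
\begin{cases}
\dot w_i=p_1w_1+p_2w_2-w_i-w_i[\phi_i(w_i-1)+b\psi_i(z-1)],\quad i=1,2,\\
\dot z=z\sum_{i}q_i[c\phi_i(w_i-1)-\psi_i(z-1)].
\end{cases}
\end{equation}
In the variables $w_1,w_2$ and $Z=b(z-1)/\ep$, its coefficients differ from those of \eqref{three} by $O(\ep)$. So \eqref{two} is positively oscillatory for all large $c$. Fix such a $c$.

\emph{Step 2: smooth profiles.} For small $\de$, choose smooth positive functions $\phi,\psi$ that take the above step values for $|x-x_0|\ge2\de$. We require that $\psi$ be nonincreasing, that $\phi$ be nonincreasing on $[0,x_0]$ and nondecreasing on $[x_0,1]$, and that $\phi=\de$ for $|x-x_0|\le\de$. The constants below do not depend on $\de$.

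Let $0=\mu_1<\mu_2<\mu_3<\cdots$ be the Neumann eigenvalues of $-\D_\phi$ in $L^2(\phi^2dx)$. A test function that is linear on $[x_0-\de,x_0+\de]$ and constant on each side shows that $\mu_2=O(\de)$. If $f(0)=f(1)=0$, the monotonicity of $\phi$ and the Cauchy--Schwarz inequality give $\phi(x)^2f(x)^2\le\int_0^1\phi^2f'^2$ for all $x$. Hence $\mu_3\ge1$.

Let $\Theta$ be the normalized second eigenfunction. It changes sign once, and $\phi^2\Theta'$ vanishes at both ends and has derivative $-\mu_2\phi^2\Theta$. So we may take $\Theta$ increasing. Since $\int\phi^2\Theta'^2=\mu_2\to0$, it is asymptotically constant on each of the two outer intervals. It is therefore uniformly bounded. Away from $x_0$, it converges to the increasing normalized step function that is orthogonal to the constants for the limiting weight.

Suppose now that $f_t=\D_\phi f$, where $f(0,\cdot)\perp1,\Theta$ and $\|f(0,\cdot)\|_\infty\le1$. For $t\le1$ we have $|f|\le1$. For $t\ge1$ the spectral theorem gives $\int\phi^2(f^2+f_x^2)\le Ce^{-2t}$. By the Sobolev inequality near the endpoints, $|f|\le Ce^{-t}$ at $x=0$ and $x=1$, for all $t\ge0$. The function $\xi=2-(x-x_0)^2\ge1$ satisfies
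$$
\D_\phi\xi=-2-4(x-x_0)\phi'/\phi\le-2\le-\xi .
$$
Comparison with $\pm Ce^{-t}\xi$ gives $\|f(t)\|_\infty\le Me^{-t}$.

The same reasoning applies to $\D_\psi$, with $x_0$ replaced by $1$ and only the constraint $f(0)=0$. It shows that the second eigenvalue of $-\D_\psi$ is at least $1$, and that $\|e^{t\D_\psi}\|\le Me^{-t}$ in the sup norm on functions orthogonal to $1$ in $L^2(\psi^2dx)$.

\emph{Step 3: conclusion.} Take $d=1/\mu_2$, which tends to infinity as $\de\to0$. As slow variables in \eqref{1d}, use the projection of $w$ onto $\operatorname{span}\{1,\Theta\}$ and the $\psi^2$-weighted mean of $z$. These projections are uniformly bounded on $C([0,1])$. By Step 2, conditions (a) and (b) of Lemma \ref{persist} hold.

On $\operatorname{span}\{1,\Theta\}$, the operator $d\D_\phi$ sends $w$ to its $\phi^2$-weighted mean minus $w$. By dominated convergence, the slow equations tend to \eqref{two}, up to a fixed linear change of coordinates. So \eqref{1d} is oscillatory for small $\de$.

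On the cycle and at the equilibrium, the fast variables tend to zero uniformly. The slow part of $w$ is monotone in $x$, and its endpoint values are close to the positive values $w_1,w_2$ of Step 1. The slow part of $z$ is also bounded away from zero. Hence $u=\phi w$ and $v=\psi z$ are positive.
\end{proof}

\end{document}
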